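\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}

\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbf{Z}}

\begin{document}
\title[An elementary proof of uniform bounds on symbolic powers]
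{An elementary proof of the uniform bounds\\ on symbolic powers in regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We give an elementary proof that $I^{(hn)} \subseteq I^n$ for every ideal $I$
  in every regular ring, where $h$ bounds the analytic spread of $I$ at its
  associated primes. The theorem is due to Ein--Lazarsfeld--Smith,
  Hochster--Huneke, Ma--Schwede, and, in full generality, Murayama.
  In mixed characteristic, the earlier proofs depend on Andr\'e's flatness lemma
  or on big Cohen--Macaulay algebras. We only adjoin roots of a regular system
  of parameters, and the deepest result we quote is the classical
  Brian\c{c}on--Skoda theorem for regular rings. Equal characteristic zero
  follows by truncating power series. The proof also covers Murayama's two
  refinements involving products of symbolic powers.
\end{abstract}

\maketitle
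\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
An ideal $I$ in a Noetherian ring $R$ has \textsl{symbolic powers}
\[
  I^{(n)} \coloneqq \bigcap_{\fp \in \Ass_R(R/I)} I^nR_\fp \cap R
  \qquad (n \ge 1).
\]
Swanson showed that if these are cofinal with the ordinary powers, then there is
a constant $k$, depending on $I$, with $I^{(kn)} \subseteq I^n$ for all $n$
\cite{Swa00}. An explicit constant, bounded by $\dim(R)$, was found by Ein,
Lazarsfeld, and Smith for smooth complex varieties \cite{ELS01} and by Hochster
and Huneke for regular rings containing a field \cite{HH02}.

Mixed characteristic became accessible after Andr\'e's proof of the direct
summand conjecture \cite{And18}. With perfectoid methods, Ma and Schwede treated
radical ideals in excellent regular rings \cite{MS18}, and Murayama then removed
both restrictions \cite{Mur21,Mur22}. The purpose of this paper is to prove
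Murayama's theorem by classical commutative algebra.

\subsection{Main theorem}
The statement we prove is the following.

\begin{alphthm}[{\cite[Theorem A]{Mur21}}]\label{thm:A}
  Let $I$ be an ideal in a regular ring $R$, and let $h \ge 1$ be an integer
  such that $IR_\fp$ has analytic spread at most $h$ for every
  $\fp \in \Ass_R(R/I)$. Then $I^{(hn)} \subseteq I^n$ for every $n \ge 1$.
\end{alphthm}

Nothing is lost by requiring $h \ge 1$. If all these analytic spreads vanish,
then $I$ is generated by an idempotent and equals all of its ordinary and
symbolic powers.

\subsection{Products of symbolic powers and a local statement}
Our argument also gives the two refinements below. In equal characteristic they
were proved by Johnson \cite{Joh14}, following \cite{HH02,HH07,TY08}.
Theorem \ref{thm:A} is the case $s = 0$ of the first one.

\begin{alphthm}[{\cite[Theorem B]{Mur21}}]\label{thm:B}
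  With $R$, $I$, and $h$ as in Theorem \ref{thm:A}, let $s_1,\ldots,s_n \ge 0$
  be integers with sum $s$, where $n \ge 1$. Then
  $I^{(s+nh)} \subseteq \prod_{i=1}^n I^{(s_i+1)}$.
\end{alphthm}

\begin{alphthm}[{\cite[Theorem C]{Mur21}}]\label{thm:C}
  If in addition $(R,\fm)$ is local and $I \subseteq \fm$, then
  $I^{(s+nh+1)} \subseteq \fm \prod_{i=1}^n I^{(s_i+1)}$.
\end{alphthm}

We deduce both from a statement that only depends on its data modulo a power of
the maximal ideal. A bar denotes integral closure, and $\ord$ denotes the
$\fm$-adic order, which is a valuation on a regular local ring.

\begin{alphthm}\label{thm:D}
  Let $(R,\fm)$ be a regular local ring of dimension $d$, and let
  $0 \ne u \in R$. Fix integers $n,h,t,M,N \ge 1$ and $s_1,\ldots,s_n \ge 0$,
  set $s = \sum_i s_i$, and assume that
  \begin{equation}\label{eq:M}
    M > n(N+d)\max\{1,\ord(u)\}.
  \end{equation}
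  Let $J_1,\ldots,J_r \subseteq R$ be ideals, each generated by $h$ elements,
  and let $c_1,\ldots,c_r \in R$ satisfy
  \begin{equation}\label{eq:hyp}
    c_\ell u \in \overline{(J_\ell+\fm^M)^t} \qquad \text{for every } \ell.
  \end{equation}
  Set $\fq_i = \bigcap_{\ell=1}^r
  \bigl((J_\ell^{s_i+1}+\fm^N) : c_\ell^2\bigr)$.
  \begin{enumerate}[label=$(\roman*)$]
    \item If $t = s+nh$, then $u \in \fq_1\cdots\fq_n$.
    \item If $t = s+nh+1$ and $u \in \fm$, then $u \in \fm\fq_1\cdots\fq_n$.
  \end{enumerate}
\end{alphthm}

\subsection{Discussion of proof strategies}
\subsubsection{Proofs via big Cohen--Macaulay algebras}
The simplest proof of Theorem \ref{thm:A} that we know in the literature is
Murayama's closure-theoretic one \cite{Mur21,Mur22}, which develops a plus
closure argument sketched in \cite[p.\ 353]{HH02}. Given $u \in I^{(hn)}$, one
passes to a faithfully flat $R$-algebra $B$ that contains $u^{1/n}$ and
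satisfies a Brian\c{c}on--Skoda theorem. The latter gives $cu^{1/n} \in IB$ for
a nonzerodivisor $c$ on $R/I$. Flatness removes $c$, and then
$u \in I^nB \cap R = I^n$.

This deduction is brief, and the difficulty lies in the existence of $B$. In
mixed characteristic, Murayama obtains $B$ from \cite{Hei01,RG18,Jia21}, and so
ultimately from the perfectoid methods of \cite{And18}. By \cite{RS24} or
\cite{MMRS25}, one can now take for $B$ the $p$-adically completed absolute
integral closure $\widehat{R^+}$, but the flatness of this ring rests on a deep
theorem of Bhatt \cite{Bha20}. The proofs by test ideals in \cite{MS18,Mur21}
need input of the same kind.

\subsubsection{Proof via roots of ideals}
We keep the outline of Murayama's argument, but do not adjoin a root of $u$.
Suppose that $R$ is complete local with perfect residue field of characteristic
$p > 0$. Adjoining the $p$-power roots of a regular system of parameters gives a
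ring $A$ that is visibly free over $R$ and a union of regular rings. In mixed
characteristic, $u$ usually has no $p$-th root in $A$. However, for every power
$q$ of $p$,
\begin{center}
  \emph{each integrally closed ideal of $A$ containing a power of $p$ is the
  $q$-th power of an ideal.}
\end{center}
This is Proposition \ref{prop:root}, and it comes down to the binomial theorem.
If $V^q$ is the integral closure of $uA+\fm^LA$ for large $L$ and $q$, then
$V^a$ can play the role of $u^{1/n}$ when $a$ is slightly larger than $q/n$.
Flatness and the Brian\c{c}on--Skoda theorem, the two properties that are hard
to secure for $B$, are classical for $A$.

The underlying Lemma \ref{lem:approx} is a version, for a single $q$-th root, of
Scholze's approximation lemma \cite[Corollary 6.7$(i)$]{Sch12} (see also
\cite[Corollary 3.6.7]{KL15}). The idea of replacing an element by a nearby
$q$-th power comes from there. We prove the lemma directly, and no result about
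perfectoid rings is used. The pigeonhole count and the limit $q \to \infty$ are
modeled on the Frobenius argument of \cite{HH02}. What is new, to our knowledge,
is that approximation within $A$ suffices for Theorem \ref{thm:A}.

Because \eqref{eq:M} does not involve $p$, Theorem \ref{thm:D} passes to equal
characteristic zero by truncation and linear algebra. This replaces the
Artin--Rotthaus theorem used in \cite{HH02}, as well as the resolutions and
vanishing theorems by which \cite{Mur21} avoids it. We assume no previously known
case of Theorem \ref{thm:A}.

\subsection{Outline}
In \S\ref{sect:prelims} we reduce to Theorem \ref{thm:D} and construct $A$.
In \S\ref{sect:roots} we take roots of ideals in $A$, and in \S\ref{sect:proof}
we prove Theorem \ref{thm:D}.

\subsection*{Conventions}
Rings are commutative and unital, and regular rings are Noetherian.

\section{Preliminaries}\label{sect:prelims}
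\subsection{Integral closure}
Let $\fa$ be an ideal in a domain $S$, which need not be Noetherian. An element
of $S$ lies in $\overline{\fa}$ if and only if it lies in $\fa\cO$ for all
valuation rings $S \subseteq \cO \subseteq \Frac(S)$ \cite[\S6.8]{SH06}. Hence
$\overline{\fa}\cdot\overline{\fb} \subseteq \overline{\fa\fb}$, and
$z^q \in \overline{\fa^q}$ implies $z \in \overline{\fa}$. We use these two
facts freely. Applied to $z = v_1\cdots v_q$, they show:
\begin{equation}\label{eq:mean}
  \text{if an ideal $V$ is generated by elements $v$ with
  $v^q \in \overline{\fa}$, then $V^q \subseteq \overline{\fa}$.}
\end{equation}
We also need the Brian\c{c}on--Skoda theorem, in the form proved by Lipman and
Sathaye in 1981. See \cite[Chapter 13]{SH06} for a textbook account and
\cite{MMRS25} for a short proof.

\begin{theorem}[\cite{LS81}]\label{thm:BS}
  If $\fa$ is an ideal generated by $k \ge 1$ elements in a regular ring, then
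  $\overline{\fa^{m+k}} \subseteq \fa^{m+1}$ for all $m \ge 0$.
\end{theorem}

\subsection{Reduction to the local statement}
\begin{lemma}\label{lem:reduction}
  Theorem \ref{thm:D} implies Theorems \ref{thm:B} and \ref{thm:C}.
\end{lemma}
\begin{proof}
  We may assume $I \ne R$. Replace $R$ by $R[X]$ for Theorem \ref{thm:B}, and by
  $R[X]_{\fm R[X]}$ for Theorem \ref{thm:C}. Under these faithfully flat
  extensions, associated primes and symbolic powers extend and the analytic
  spreads are unchanged \cite[Discussion 2.3$(b)$]{HH02}. The associated primes
  $\fp_1,\ldots,\fp_r$ of $R/I$ now have infinite residue fields. So there are
  ideals $J_\ell \subseteq I$, each generated by $h$ elements, such that
  $IR_{\fp_\ell}$ is integral over $J_\ell R_{\fp_\ell}$
  \cite[Proposition 8.3.7]{SH06}.

  Let $u \in I^{(t)}$, where $t = s+nh$ for Theorem \ref{thm:B} and
  $t = s+nh+1$ for Theorem \ref{thm:C}. In the second case $u \in \fm$. Since
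  $u$ is integral over $J_\ell^tR_{\fp_\ell}$, clearing denominators gives
  $c_\ell \in R - \fp_\ell$ with $c_\ell u \in \overline{J_\ell^t}$. Let $\fk_i$
  be the kernel of the $R$-linear map
  \[
    \varphi_i\colon R \longrightarrow E_i \coloneqq
    \bigoplus_{\ell=1}^r R/J_\ell^{s_i+1}, \qquad
    1 \longmapsto (c_1^2,\ldots,c_r^2).
  \]
  Then $\fk_i \subseteq I^{(s_i+1)}$, since $J_\ell \subseteq I$ and
  $c_\ell \notin \fp_\ell$. It is therefore enough to prove that
  $u \in \prod_i \fk_i$, respectively $u \in \fm\prod_i \fk_i$. Kernels commute
  with localization, so we may assume that $(R,\fm)$ is local and $u \ne 0$.

  Condition \eqref{eq:hyp} holds for every $M$, so Theorem \ref{thm:D} applies
  for every $N$, with $\fq_i = \varphi_i^{-1}(\fm^NE_i)$. The Artin--Rees lemma
  for the inclusions $\im(\varphi_i) \subseteq E_i$ gives an integer $k$ such
  that $\fq_i \subseteq \fk_i + \fm^{N-k}$ for all $i$ and all $N \ge k$. Thus
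  the desired membership holds modulo every power of $\fm$, and Krull's
  intersection theorem finishes the proof.
\end{proof}

\subsection{Adjoining roots of parameters}
\begin{notation}\label{notation:A}
  Let $(R,\fm)$ be a complete regular local ring with perfect residue field of
  characteristic $p > 0$, and let $x_1,\ldots,x_d$ be a regular system of
  parameters. Set
  \[
    R_e \coloneqq R[X_1,\ldots,X_d]/(X_1^{p^e}-x_1,\ldots,X_d^{p^e}-x_d),
    \qquad A \coloneqq \bigcup_{e \ge 0} R_e,
  \]
  where $R_e \to R_{e+1}$ sends $X_i$ to $X_i^p$. We write $x_i^{1/p^e}$ for the
  class of $X_i$ in $R_e$.
\end{notation}

The following properties are standard. For $(iv)$, compare
\cite[Lemma 3.9]{BMS18}.

\begin{lemma}\label{lem:tower}
  In the situation of Notation \ref{notation:A}, let $Q$ be a power of $p$.
  \begin{enumerate}[label=$(\roman*)$]
    \item $A$ is a local domain $(A,\fm_A)$ that is free over $R$. There is an
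      $R$-linear map $\sigma\colon A \to R$ with $\sigma(1) = 1$ and
      $\sigma(\fm_A) \subseteq \fm$.
    \item If $G \subseteq A$ is an ideal generated by $k \ge 1$ elements, then
      $\overline{G^{m+k}} \subseteq G^m$ for all $m \ge 0$.
    \item Every element of $A$ is congruent to a $Q$-th power modulo $pA$.
    \item There is an element $\rho \in A$ with $\rho^QA = pA$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The ring $R_e$ is finite free over $R$, and its only maximal ideal is
  generated by the $d$ elements $x_i^{1/p^e}$. So $R_e$ is a complete regular
  local ring with the same residue field as $R$. The monomials $x^\alpha$ with
  all $\alpha_i \in \ZZ[1/p] \cap [0,1)$ form an $R$-basis of $A$, and those
  other than $1$ lie in $\fm_A$. Taking $\sigma$ to be the coefficient of $1$
  proves $(i)$. For $(ii)$, the generators of $G$ and any given equation of
  integral dependence are defined over some $R_e$, where Theorem \ref{thm:BS}
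  applies.

  By the Cohen structure theorem, each element of $R_e/pR_e$ is a power series
  in the $x_i^{1/p^e}$ with coefficients in a perfect field. Taking $p$-th roots
  term by term gives a $p$-th root in $R_{e+1}/pR_{e+1}$, and $(iii)$ follows.
  For $(iv)$, write $p = \sum_i a_ix_i$, choose $b_i \in A$ with
  $a_i \equiv b_i^Q \bmod pA$, and set $\rho = \sum_i b_ix_i^{1/Q}$. Then
  $\rho^Q \equiv \sum_i b_i^Qx_i \equiv p$ modulo $p\fm_A$, so $\rho^Q$ is a
  unit multiple of $p$.
\end{proof}

\section{Roots of integrally closed ideals}\label{sect:roots}
We keep Notation \ref{notation:A} in this section, and fix a power $q$ of $p$.
By Lemma \ref{lem:tower}$(iv)$, there is $\rho \in A$ with $\rho^{pq}A = pA$.
Setting $\pi \coloneqq \rho^q$, we have
\begin{equation}\label{eq:pi}
  p \in \pi^2A \qquad \text{and} \qquad \pi^p \in \fm A.
\end{equation}
We allow $R$ to have characteristic $p$, in which case $\pi = 0$.

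\subsection{Existence of roots}
Lemma \ref{lem:tower}$(iii)$ writes every element as a $q$-th power up to an
error in $\pi A$. The next lemma makes the error small relative to a given
ideal.

\begin{lemma}[{cf.\ \cite[Corollary 6.7$(i)$]{Sch12}}]\label{lem:approx}
  Let $\fa \subseteq A$ be an integrally closed ideal containing $\pi^k$ for
  some $k \ge 0$. For every $f \in \fa$, there is $g \in A$ with
  $f - g^q \in \pi\fa$.
\end{lemma}
\begin{proof}
  We induct on $k$. If $k = 0$, then $\fa = A$ and Lemma \ref{lem:tower}$(iii)$
  applies. Let $k \ge 1$ and set $\fb = (\fa : \pi)$. This ideal contains $f$
  and $\pi^{k-1}$, and it is integrally closed because
  $\pi\overline{\fb} \subseteq \overline{\pi\fb} \subseteq \fa$. Using the
  inductive hypothesis for $\fb$ twice, we find $v,w \in A$ and
  $f',f'' \in \fb$ with
  \[
    f = v^q + \pi f', \qquad f' = w^q + \pi f''.
  \]
  Thus $f = v^q + (\rho w)^q + \pi^2f''$. Both $v^q$ and $w^q$ lie in $\fb$, so
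  $v^iw^{q-i} \in \fb$ for $0 \le i \le q$ by \eqref{eq:mean}. Since $p$ divides
  $\binom{q}{i}$ for $0 < i < q$, we conclude from \eqref{eq:pi} that
  \[
    f - (v+\rho w)^q \in \pi^2\fb + p\fb = \pi^2\fb \subseteq \pi\fa. \qedhere
  \]
\end{proof}

\begin{proposition}\label{prop:root}
  If $\fa \subseteq A$ is an integrally closed ideal containing a power of
  $\pi$, then $\fa = V^q$ for some ideal $V \subseteq A$.
\end{proposition}
\begin{proof}
  Let $V$ be generated by all $v \in A$ with $v^q \in \fa$. Then
  $V^q \subseteq \fa$ by \eqref{eq:mean}, and $\fa \subseteq V^q + \pi\fa$ by
  Lemma \ref{lem:approx}. Iterating gives $\fa \subseteq V^q + \pi^kA$ for all
  $k$. If $\pi^k \in \fa$, then $\rho^k \in V$, so $\pi^k \in V^q$ and
  $\fa \subseteq V^q$.
\end{proof}

\subsection{A Brian\c{c}on--Skoda-type containment for roots}
The ideal $G$ below serves as a $q$-th root of $J+\fm^M$. The point is that,
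when $M$ is large, adding $\fm^M$ to $J$ costs only a small amount $\varepsilon$
in the exponent.

\begin{proposition}\label{prop:skoda}
  Let $J = (f_1,\ldots,f_h) \subseteq R$ with $h \ge 1$, let $M,N \ge 1$ be
  integers, and set
  \[
    \varepsilon = \frac{N+d}{M}, \qquad C = pN(h+d).
  \]
  There is an ideal $G \subseteq A$ such that
  $J + \fm^M \subseteq \overline{G^q}$ and
  \[
    \overline{G^m} \subseteq (J^{j+1}+\fm^N)A
  \]
  for all integers $j \ge 0$ and $m \ge (j+h+\varepsilon)q + C$.
\end{proposition}
\begin{proof}
  The ideal $\fa = \overline{(J+\fm^M)A}$ contains $\pi^{pM}$ by \eqref{eq:pi}.
  By Lemma \ref{lem:approx}, there are $g_i \in A$ with
  $f_i - g_i^q \in \pi\fa$. Set
  \[
    G = \bigl(g_1,\ldots,g_h,\ x_1^{M/q},\ldots,x_d^{M/q}\bigr).
  \]
  For every valuation ring $A \subseteq \cO \subseteq \Frac(A)$, we have
  $\fm^M\cO = (x_1^M,\ldots,x_d^M)\cO \subseteq G^q\cO$, and hence
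  $\fa\cO = (J+\fm^M)\cO \subseteq G^q\cO + \pi\fa\cO$. Iterating gives
  $\fa\cO \subseteq G^q\cO + \pi^{pM}\cO = G^q\cO$. So
  $\fa \subseteq \overline{G^q}$. This proves the first assertion, and shows
  that
  \begin{equation}\label{eq:fg}
    f_i \in \overline{G^q} \qquad \text{and} \qquad
    g_i^q \in f_i + \pi\overline{G^q}.
  \end{equation}

  Write $\fc = (J^{j+1}+\fm^N)A$. We claim that
  \begin{equation}\label{eq:step}
    \overline{G^{m+h+d}} \subseteq G^m \subseteq \fc + \pi\overline{G^m}
    \qquad \text{for all integers } m \ge (j+h+\varepsilon)q.
  \end{equation}
  The first inclusion is Lemma \ref{lem:tower}$(ii)$. For the second, let $\mu$
  be a monomial of degree $m$ in the generators of $G$. Either $\mu$ has degree
  at least $\varepsilon q$ in the $x_i^{M/q}$, or it has degree at least
  $(j+h)q$ in the $g_i$. In the first case, $\mu$ is a multiple of some
  $x^\alpha$ with $\sum_i \alpha_i \ge N+d$. Then
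  $\sum_i \lfloor \alpha_i \rfloor \ge N$, so $\mu \in \fm^NA$. In the second
  case, the exponents $\beta_i$ of the $g_i$ satisfy
  $\sum_i \lfloor \beta_i/q \rfloor > \sum_i \beta_i/q - h \ge j$, so
  \[
    \mu \in g_{i_1}^q \cdots g_{i_{j+1}}^q\,G^{m-(j+1)q}
  \]
  for some indices $i_1,\ldots,i_{j+1}$, not necessarily distinct. Substituting
  \eqref{eq:fg} and expanding gives $\mu \in J^{j+1}A + \pi\overline{G^m}$. This
  proves the claim.

  For $m \ge (j+h+\varepsilon)q + C$, we can apply \eqref{eq:step} $pN$ times in
  succession. We obtain $\overline{G^m} \subseteq \fc + \pi^{pN}A$, and
  $\pi^{pN} \in \fm^NA \subseteq \fc$ by \eqref{eq:pi}.
\end{proof}

\section{Proof of main theorems via roots of ideals}\label{sect:proof}
By Lemma \ref{lem:reduction}, only Theorem \ref{thm:D} remains to be shown.

\subsection{Proof in positive residue characteristic}\label{sect:charp}
\begin{proof}[Proof of Theorem \ref{thm:D} when $R/\fm$ has characteristic $p>0$]
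  There is a flat local map from $R$ to a complete Noetherian local ring with
  perfect residue field whose maximal ideal is generated by $\fm$
  \cite[Chapitre 0, Proposition 10.3.1]{EGAIII}. That ring is regular of
  dimension $d$. By faithful flatness, passing to it preserves $\ord(u)$,
  commutes with the formation of the $\fq_i$, and does not affect ideal
  membership. We may therefore use Notation \ref{notation:A}.

  \smallskip
  \emph{Step 1: Choice of $q$.}
  The constants $\varepsilon$ and $C$ of Proposition \ref{prop:skoda} do not
  depend on $q$. Set
  \[
    a_i = \biggl\lceil \frac{(s_i+h+\varepsilon)q+C}{t} \biggr\rceil,
    \qquad a = \sum_{i=1}^n a_i.
  \]
  As $q$ runs through the powers of $p$, the ratio $a/q$ tends to
  $(s+nh+n\varepsilon)/t$. By \eqref{eq:M}, we have
  $0 < n\varepsilon\max\{1,\ord(u)\} < 1$. So we can fix $q$ such that
  \begin{equation}\label{eq:choice}
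    \begin{aligned}
      &q < a < 2q \ \text{ and } \ (a-q)\ord(u) < q &&\text{in case } (i),\\
      &a < q &&\text{in case } (ii).
    \end{aligned}
  \end{equation}

  \emph{Step 2: A substitute for $u^{1/q}$.}
  By Proposition \ref{prop:root}, there is an ideal $V \subseteq A$ with
  \[
    V^q = \overline{uA + \fm^{Mt}A}.
  \]
  Fix $\ell$, and let $G$ be the ideal given by Proposition \ref{prop:skoda} for
  $J = J_\ell$. Then $\overline{G^{qt}}$ contains $\fm^{Mt}$, and it contains
  $c_\ell u$ by \eqref{eq:hyp}. Hence it contains $c_\ell V^q$. Since
  $a_i \le 2q$, we get
  \[
    (c_\ell^2V^{a_i})^q \subseteq (c_\ell V^q)^{a_i}
    \subseteq \overline{G^{qta_i}}.
  \]
  By Proposition \ref{prop:skoda} and the definition of $a_i$, it follows that
  \[
    c_\ell^2V^{a_i} \subseteq \overline{G^{ta_i}}
    \subseteq (J_\ell^{s_i+1}+\fm^N)A.
  \]
  This holds for every $\ell$. The flat extension $R \to A$ commutes with finite
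  intersections and with colons by elements, so $V^{a_i} \subseteq \fq_iA$.
  Writing $\fq = \fq_1\cdots\fq_n$, we have shown that
  \[
    u \in V^q \qquad \text{and} \qquad V^a \subseteq \fq A.
  \]

  \emph{Step 3: Return to $R$.}
  In case $(i)$, we have $uV^{a-q} \subseteq \fq A$. If $u \notin \fq$, then
  flatness gives $V^{a-q} \subseteq (\fq:u)A \subseteq \fm A$, and therefore
  \[
    u^{a-q} \in (V^{a-q})^q \cap R \subseteq \fm^qA \cap R = \fm^q.
  \]
  This means that $(a-q)\ord(u) \ge q$, contrary to \eqref{eq:choice}.

  In case $(ii)$, we have $V \subseteq \fm_A$ because $u \in \fm$. Since
  $a < q$, we get $u \in V^aV^{q-a} \subseteq \fq\fm_A$. The map $\sigma$ of
  Lemma \ref{lem:tower}$(i)$ then gives $u = \sigma(u) \in \fq\fm$.
\end{proof}

\subsection{Proof in equal characteristic zero}
\begin{proof}[Proof of Theorem \ref{thm:D} when $R/\fm$ has characteristic zero]
  After completing, we have $R = K[[x]]$ for a field $K$ and variables
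  $x = x_1,\ldots,x_d$. Let $\fc$ be $\fq_1\cdots\fq_n$ in case $(i)$ and
  $\fm\fq_1\cdots\fq_n$ in case $(ii)$, so that $\fm^{nN+1} \subseteq \fc$.
  Neither the hypotheses nor the conclusion change if we alter $u$, the
  $c_\ell$, and the generators of the $J_\ell$ by elements of a sufficiently
  high power of $\fm$. So we may assume that all of these are polynomials.

  With $z = c_\ell u$ and $\fa = (J_\ell+(x)^M)^t$, condition \eqref{eq:hyp}
  says that $z^{k+1} \in \fa(\fa+(z))^k$ for some $k$. Formed in $K[x]$, the
  ideal on the right contains a power of $(x)$, so the membership already holds
  in $K[x]$. Hence these memberships hold in $D[x]$ for some finitely generated
  $\ZZ$-subalgebra $D \subseteq K$ over which all the data are defined. We
  enlarge $D$ so that the nonzero coefficients of $u$ are units. Then for every
  map from $D$ to a field $F$, the images of the data in $F[[x]]$ satisfy the
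  hypotheses of Theorem \ref{thm:D}.

  Define $\fq_{i,D},\fc_D \subseteq D[x]$ and $\fc_F \subseteq F[x]$ by the same
  formulas as $\fq_i$ and $\fc$, with $(x)$ in place of $\fm$. Thus $\fq_{i,D}$
  is the kernel of the $D[x]$-linear map
  \[
    \psi_i\colon D[x] \longrightarrow
    \bigoplus_{\ell=1}^r D[x]\big/\bigl(J_\ell^{s_i+1}+(x)^N\bigr), \qquad
    1 \longmapsto (c_1^2,\ldots,c_r^2).
  \]
  The targets and cokernels of the $\psi_i$ are finitely generated $D$-modules,
  and so are $D[x]/\fc_D$ and $D[x]/(\fc_D+(u))$. After inverting a nonzero
  element of $D$, they are all free. The kernels of the $\psi_i$ then commute
  with base change, so $\fc_F = \fc_DF[x]$. Therefore $u \in \fc_F$ if and only
  if $D[x]/\fc_D$ and $D[x]/(\fc_D+(u))$ have the same rank, a condition that
  does not depend on $F$.

  Take for $F$ the quotient of $D$ by a maximal ideal, which is a finite field.
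  By \S\ref{sect:charp} we have $u \in \fc_FF[[x]] \cap F[x] = \fc_F$, where the
  equality holds because $\fc_F$ contains a power of $(x)$. So the ranks agree,
  and taking $F = K$ gives $u \in \fc$.
\end{proof}

\begin{thebibliography}{MMRS25}

\bibitem[And18]{And18} Y. Andr\'e, \emph{La conjecture du facteur direct},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{127} (2018), 71--93.

\bibitem[Bha20]{Bha20} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral
closures}, arXiv:2008.08070.

\bibitem[BMS18]{BMS18} B. Bhatt, M. Morrow, and P. Scholze, \emph{Integral
$p$-adic Hodge theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{128}
(2018), 219--397.

\bibitem[EGAIII]{EGAIII} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements
de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. Inst. Hautes
\'Etudes Sci. \textbf{11} (1961).

\bibitem[ELS01]{ELS01} L. Ein, R. Lazarsfeld, and K. E. Smith, \emph{Uniform
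bounds and symbolic powers on smooth varieties}, Invent. Math. \textbf{144}
(2001), 241--252.

\bibitem[Hei01]{Hei01} R. C. Heitmann, \emph{Extensions of plus closure},
J. Algebra \textbf{238} (2001), 801--826.

\bibitem[HH02]{HH02} M. Hochster and C. Huneke, \emph{Comparison of symbolic and
ordinary powers of ideals}, Invent. Math. \textbf{147} (2002), 349--369.

\bibitem[HH07]{HH07} M. Hochster and C. Huneke, \emph{Fine behavior of symbolic
powers of ideals}, Illinois J. Math. \textbf{51} (2007), 171--183.

\bibitem[Jia21]{Jia21} Z. Jiang, \emph{Closure operations in complete local
rings of mixed characteristic}, J. Algebra \textbf{580} (2021), 366--398.

\bibitem[Joh14]{Joh14} M. R. Johnson, \emph{Containing symbolic powers in
regular rings}, Comm. Algebra \textbf{42} (2014), 3552--3557.

\bibitem[KL15]{KL15} K. S. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge
theory: foundations}, Ast\'erisque \textbf{371} (2015).

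\bibitem[LS81]{LS81} J. Lipman and A. Sathaye, \emph{Jacobian ideals and a
theorem of Brian\c{c}on--Skoda}, Michigan Math. J. \textbf{28} (1981), 199--222.

\bibitem[MMRS25]{MMRS25} L. Ma, P. M. McDonald, R. R.G., and K. Schwede,
\emph{The Brian\c{c}on--Skoda theorem for pseudo-rational and Du Bois
singularities and uniformity in excellent rings}, arXiv:2510.11540.

\bibitem[MS18]{MS18} L. Ma and K. Schwede, \emph{Perfectoid multiplier/test
ideals in regular rings and bounds on symbolic powers}, Invent. Math.
\textbf{214} (2018), 913--955.

\bibitem[Mur21]{Mur21} T. Murayama, \emph{Uniform bounds on symbolic powers in
regular rings}, arXiv:2111.06049.

\bibitem[Mur22]{Mur22} T. Murayama, \emph{Closure-theoretic proofs of uniform
bounds on symbolic powers in regular rings}, arXiv:2205.01153.

\bibitem[RG18]{RG18} R. R.G., \emph{Closure operations that induce big
Cohen--Macaulay algebras}, J. Pure Appl. Algebra \textbf{222} (2018),
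1878--1897.

\bibitem[RS24]{RS24} S. Rodr\'iguez-Villalobos and K. Schwede, \emph{The
Brian\c{c}on--Skoda theorem via weak functoriality of big Cohen--Macaulay
algebras}, arXiv preprint, 2024.

\bibitem[Sch12]{Sch12} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. Inst.
Hautes \'Etudes Sci. \textbf{116} (2012), 245--313.

\bibitem[SH06]{SH06} I. Swanson and C. Huneke, \emph{Integral closure of ideals,
rings, and modules}, London Math. Soc. Lecture Note Ser., vol. 336, Cambridge
Univ. Press, 2006.

\bibitem[Swa00]{Swa00} I. Swanson, \emph{Linear equivalence of ideal
topologies}, Math. Z. \textbf{234} (2000), 755--775.

\bibitem[TY08]{TY08} S. Takagi and K.-i. Yoshida, \emph{Generalized test ideals
and symbolic powers}, Michigan Math. J. \textbf{57} (2008), 711--724.

\end{thebibliography}
\end{document}
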